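# ON THE MULTIFRACTAL SPECTRUM OF PINNING MODELS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the critical exponents of all positive moments of the local order parameter of the disordered pinning model, that is, of the quenched probability $\rho$ that a site in the bulk is a contact. Let $1+\alpha$ be the exponent of the inter-arrival law, and let $\xi$ be the inverse free energy or, at the critical point, the size of the system. Whenever disorder shifts the critical point, we show that $\mathbb E\rho^q=\xi^{-\min((1+\alpha)q,\,1)+o(1)}$. This proves the multifractality suggested by simulations of Monthus and Garel and left open by Giacomin and Toninelli. When there is no shift we show, for all disorder strengths but at most one, that $\mathbb E\rho^q=\xi^{-(1-\alpha)\min(q,\,p_*)+o(1)}$ for a finite $p_*\ge1/(1-\alpha)$. Irrelevant disorder therefore produces multifractality too, but only in high moments. The main tool is an inequality that controls sums of partition functions by their maximum.

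**1. Introduction.** At the critical point of a homogeneous system, the size of the order parameter is described by one exponent. With quenched disorder, the order parameter at a given site is a random variable, and each of its moments may have an exponent of its own. This phenomenon, called *multifractality*, was predicted for diluted ferromagnets by Ludwig [19]. The family of exponents describes the disordered critical state in some detail: it tells whether order sets in evenly across the sample or on a sparse set of favorable places. Computing it is hard, because the critical point is usually unknown and the moments may be governed by rare samples.

Pinning models are a natural place to try. They are indexed by an exponent $\alpha>0$, and the Harris criterion for them is now a theorem. Weak disorder changes neither the critical point nor the free energy exponent if $\alpha<1/2$ [1, 17, 22]. Any disorder shifts the critical point if $\alpha>1/2$ [2, 9], and the marginal case is settled in [4, 12]. Much less is known about the critical state once the shift has occurred. The transition is at least of second order [13], and strictly below the critical point there are at most logarithmically many contacts [3]. Finer predictions [10, 21] have been confirmed for a recursive toy model [8].

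Monthus and Garel [20] studied the local order parameter numerically, for marginal and for relevant disorder, and found multifractal behavior. They also argued that the exponents saturate at the value one for moments of very high order. Giacomin and Toninelli [15, Proposition 2.7] proved that, for weak and irrelevant disorder, the second moment stays comparable to the square of the first. They pointed out that this should fail when disorder is relevant. To our knowledge that failure has not been proved, and no multifractal exponent of the model has been computed.

In this work we determine the whole spectrum, both on approaching the critical point in infinite volume and at the critical point in finite volume. It consists of two straight pieces. For relevant disorder it depends on $\alpha$ alone, and it saturates at one from the order $1/(1+\alpha)$ on. For irrelevant disorder it follows the homogeneous spectrum up to a finite order, larger than one, and is then constant. Thus disorder is relevant exactly when the break occurs before the first moment. No smallness of the disorder is required. One value of the disorder strength, in the irrelevant regime, is left out.

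Several ingredients come from earlier work: the rare stretch strategy [6, 13], fractional moments [9, 23] and the martingale approach [17]. The idea of organizing the analysis around the moment threshold of the partition function comes from the work of Junk and Lacoin on directed polymers in a bulk random environment (see [16] and references therein). Theorem 2.1 and Proposition 2.10 below are pinning counterparts of results obtained there. The expansion that ends Section 3.2 is close in spirit to one used by Lacoin [18].

## 2. The disordered model and its order parameter.

2.1. *The renewal sequence.* Let $\tau$ be a renewal sequence with law $\mathbf P$, with $\tau_0=0$ and
$$K(n):=\mathbf P(\tau_1=n)=\frac{L(n)}{n^{1+\alpha}},\qquad \sum_{n\ge1}K(n)=1. \tag{2.1}$$
Here $\alpha>0$ and $L$ is positive and slowly varying. We set $\overline K(n):=\mathbf P(\tau_1>n)$, $u(n):=\mathbf P(n\in\tau)$ and $\theta:=1/(1+\alpha)$. We use two standard facts [5]. First, there is $C_K\ge1$ such that
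$$K(m)\le C_K\max(1,n/m)^{2+\alpha}K(n)\qquad\text{for all }m,n\ge1. \tag{2.2}$$
Second,
$$\sum_{n=0}^Nu(n)\asymp\frac{N}{\mathbf E[\tau_1\wedge N]}=N^{\min(\alpha,1)+o(1)}, \tag{2.3}$$
and if $\alpha<1$ these quantities are of order $1/\overline K(N)$. All intervals below are intervals of integers.

2.2. *The model.* Let $(\omega_n)_{n\in\mathbb Z}$ be independent standard normal variables, with law $\mathbb P$. Fix $\beta>0$ and set $\zeta_n:=e^{\beta\omega_n+h}$. The weight of a finite set $A=\{t_0<\dots<t_k\}$ is
$$w(A):=\zeta_{t_0}\prod_{i=1}^kK(t_i-t_{i-1})\zeta_{t_i}. \tag{2.4}$$
Let $\widehat Z_{a,b}$ be the total weight of the sets with minimum $a$ and maximum $b$. The pinning measure $\mathbf P_{a,b}$ is the law of a random set $\tau$ chosen among them proportionally to $w$. The points of $\tau$ are called contacts.

The usual partition function is $Z_{a,b}:=\widehat Z_{a,b}/\zeta_a$, which depends only on the environment in $(a,b]$. We write $Z_n:=Z_{0,n}$. For an interval $I$, let $S(I)$ be the total weight of its nonempty subsets. For $a<b<c$ we have
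$$Z_{a,c}\ge Z_{a,b}Z_{b,c},\qquad K(b-a)\zeta_b\le Z_{a,b}\le\max_{a<k\le b}\widehat Z_{k,b}\le S((a,b]). \tag{2.5}$$
Since $K\le1$, adjacent intervals $I$ and $J$ satisfy
$$1+S(I\cup J)\le(1+S(I))(1+S(J)). \tag{2.6}$$

The free energy $\mathrm F=\mathrm F(\beta,h):=\lim_N N^{-1}\log Z_N$ exists almost surely and in $L^1$. It is convex, and it is positive exactly when $h$ exceeds a finite value $h_c=h_c(\beta)$ [11]. For $h>h_c$, the probability $\mathbf P_{a,b}(0\in\tau)$ converges in $L^1(\mathbb P)$, as $a\to-\infty$ and $b\to+\infty$, to a limit $\mathbf P_{\infty,\omega}(0\in\tau)$. Moreover $\mathrm F$ is smooth there and
$$\mathbb E\,\mathbf P_{\infty,\omega}(0\in\tau)=\partial_h\mathrm F. \tag{2.7}$$
For these facts see [14] and [15, Section 2].

2.3. *The annealed bound and the moment threshold.* By Jensen's inequality, $h_c\ge h_c^a:=-\beta^2/2$. We call the disorder *relevant* if this inequality is strict, and *irrelevant* otherwise. Define
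$$p_*:=\sup\{p>0:\ \mathbb EZ_n^p\le1\text{ for every }n,\text{ at }h=h_c\}, \tag{2.8}$$
with $\sup\emptyset=0$. By Jensen's inequality and continuity, the bound in (2.8) holds for every $p\in(0,p_*]$.

THEOREM 2.1. *For every $\alpha>0$ and $\beta>0$, one of the following holds.*

(R) *Disorder is relevant and $p_*=1/(1+\alpha)$.*

(I) *Disorder is irrelevant, $\alpha<1$ and $1/(1-\alpha)\le p_*<\infty$.*

Define $\beta_2$ by $(e^{\beta_2^2}-1)\sum_{n\ge1}u(n)^2=1$, with $\beta_2=0$ if the series diverges. At $h=h_c^a$, $\mathbb EZ_n^2$ is the partition function of a homogeneous model, with reward $\beta^2$, built on the intersection of two copies of $\tau$. It is at most one if $\beta\le\beta_2$, and it grows exponentially otherwise [15, Sections 2.3 and 2.5]. Hence, in case (I), $p_*\ge2$ if and only if $\beta\le\beta_2$. Case (R) occurs for every $\beta$ if $\beta_2=0$ [4], and for large $\beta$ whatever $\alpha$ is [23].

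2.4. *The spectrum.* We consider two ways of reaching criticality.

(L1) $h\searrow h_c$, with $\rho:=\mathbf P_{\infty,\omega}(0\in\tau)$ and $\xi:=1/\mathrm F(\beta,h)$.

(L2) $h=h_c$ and $N\to\infty$, with $\rho:=\mathbf P_{-N,N}(0\in\tau)$ and $\xi:=N$.

The first is the setting of [15], and the second is the finite-size setting of [20]. In both, $\xi\to\infty$. Set $\kappa:=1+\alpha$ in case (R) and $\kappa:=1-\alpha$ in case (I).

THEOREM 2.2. *Assume either* (R), *or* (I) *with $\beta\ne\beta_2$. In both limits, $-\log\rho/\log\xi\to\kappa$ in probability. Moreover*
$$\mathbb P(\rho\ge\xi^{-x})=\xi^{-p_*(\kappa-x)+o(1)}\qquad\text{for every }x\in(0,\kappa), \tag{2.9}$$
$$\mathbb E\rho^q=\xi^{-\kappa\min(q,p_*)+o(1)}\qquad\text{for every }q>0. \tag{2.10}$$

For relevant disorder the exponent in (2.10) is $\min((1+\alpha)q,1)$. Its flat part can be described up to constants.

THEOREM 2.3. *Assume* (R) *and let $\rho$ be as in* (L1). *For every $q>1/(1+\alpha)$ there is $C$ such that*
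$$C^{-1}\partial_h\mathrm F\le\mathbb E\rho^q\le C\,\partial_h\mathrm F\qquad\text{for }h_c<h\le h_c+1. \tag{2.11}$$
*Moreover, as $h\searrow h_c$,*
$$\partial_h\mathrm F=\mathrm F^{1+o(1)}. \tag{2.12}$$

So, although the contact density vanishes at $h_c$, it is carried by sites that are visited with a probability of order one. The next statement answers the question raised after Proposition 2.7 of [15].

COROLLARY 2.4. (a) *Under the assumptions of Theorem 2.2, $\mathbb E\rho^2/(\mathbb E\rho)^2=\xi^{y+o(1)}$. Here $y=1$ in case* (R) *and $y=(1-\alpha)\max(2-p_*,0)$ in case* (I). *In particular, this ratio diverges whenever disorder is relevant, and also for every $\beta>\beta_2$.*

(b) *Assume* (R), *and that the concave function $h_c(\cdot)$ is differentiable at $\beta$. Then, in the limit* (L1),
$$\frac{\mathbb E\rho^2}{\mathbb E\rho}\longrightarrow1+\frac{h_c'(\beta)}{\beta}>0.$$

The ratio in (b) is the fraction of the contacts of one replica that are shared by a second one.

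REMARK 2.5. In case (I), the condition $\mathbb EZ_1^{p_*}\le1$ gives $p_*\le1+2|\log K(1)|/\beta^2$. If $\beta\le\beta_2$, Nelson's hypercontractive inequality bounds the $L^p$ norm of $Z_n$, for $p=1+\beta_2^2/\beta^2$, by the $L^2$ norm of the annealed-critical partition function at $\beta_2$. Hence $p_*\ge1+\beta_2^2/\beta^2$. For weak disorder, multifractality thus begins at moments of order $\beta^{-2}$, which is why it is not seen in [15]. We make no claim on the spectrum at $\beta=\beta_2$.

REMARK 2.6. Integrating (2.12) shows that, in case (R), $\mathrm F$ vanishes faster than any power of $h-h_c$, in agreement with [10, 21]. This is why the moments must be measured against $\xi$, and not against $h-h_c$. We do not study the form of the singularity of $\mathrm F$.

2.5. *Rare regions and a counting inequality.* The heuristic picture behind Theorem 2.2 is as follows. With relevant disorder, a typical site lies in a gap of length $\xi$, and splitting this gap costs $K(\xi)$. With irrelevant disorder, the cost is the homogeneous one, $u(\xi)$. In both cases, a short stretch of environment next to the site multiplies the contact probability by $t$ with probability about $t^{-p_*}$.

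The proofs rest on the four statements below, which are proved in Section 5. From now on $h\in[h_c,h_c+2]$. The constants $c,C$ may depend on $K$, on $\beta$ and on auxiliary exponents, but not on $h$, on thresholds or on lengths. In an exponent, $O(\varepsilon)$ is bounded by $\varepsilon$ times a constant that depends only on $\alpha$.

LEMMA 2.7. (a) *Let $\varepsilon>0$ and $r:=\mathbb P(\max_{1\le a\le b\le n}\widehat Z_{a,b}\ge T)$. Then*
$$\mathrm F\ge\frac rn\Big[\log T-(1+\alpha+\varepsilon)\log\frac nr-C\Big].$$
(b) *For $n,T\ge2$, we have $\mathrm F\cdot\mathbb P(S([1,n])\le T)\le C\log(nT)/n$.*

Let $\sigma_T:=\inf\{n:Z_n\ge T\}$.

LEMMA 2.8. (a) *For $p>p_*$ there are integers $1\le\ell_k\le Ck$, not depending on $h$, such that $\mathbb P(Z_{\ell_k}\ge e^k)\ge ce^{-pk}$ for all $k\ge1$.*

(b) *At $h=h_c$, we have $\mathbb P(\sigma_T<\infty)\le T^{-p_*}$ for $T>1$.*

The central estimate comes next. Each time a partition function comes close to a level $T$, the environment that follows has a chance to push it above $T$. So it cannot come close very often while staying below.

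PROPOSITION 2.9. *For $p>p_*$, $T>1$ and $n\ge2$,*
$$\mathbb E\sum_{0\le k<\sigma_T}Z_k^p\le CT^p\,\mathbb P(\sigma_T<\infty), \tag{2.13}$$
$$\mathbb E\Big[\sum_{0\le a\le b\le n}Z_{a,b}^p\ ;\ \max_{0\le a\le b\le n}Z_{a,b}<T\Big]\le C(\log n)^2\,T^p. \tag{2.14}$$

Finally, the partition function with free endpoint is
$$W_n:=\mathbf E\Big[\prod_{k\in\tau\cap[1,n]}\zeta_k\Big]=\sum_{a=0}^nZ_a\overline K(n-a). \tag{2.15}$$
At $h=h_c^a$ it is a martingale of mean one.

PROPOSITION 2.10. *Assume* (I), *$\beta\ne\beta_2$ and $h=h_c$. Then $\sup_n\|W_n\|_p<\infty$ for $1\le p<p_*$, and $\inf_nW_n>0$ almost surely.*

## 3. Counting procedure and proof of the main results.

3.1. *Proof of Theorem 2.1.* We work at $h=h_c$. Since $\mathbb EZ_1^p\to\infty$ as $p\to\infty$, $p_*$ is finite.

Suppose that $p_*<\theta$. Choose $p>p_*$ and $\varepsilon>0$ with $(1+\alpha+\varepsilon)p<1$, and apply Lemma 2.7(a) with $n=\ell_k$ and $T=e^k$. By (2.5) and Lemma 2.8(a), $r\ge ce^{-pk}$. For large $k$ we obtain $\mathrm F(\beta,h_c)>0$, which is false. Hence $p_*\ge\theta$.

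By (2.13) and Lemma 2.8(b),
$$\mathbb E\sum_{n<\sigma_T}Z_n^p\le CT^{p-p_*}\qquad(p>p_*). \tag{3.1}$$

Suppose now that $p_*\le1$. For $\delta\in(0,\theta/2)$, set $\gamma:=p_*-\delta$ and $z_n:=\mathbb EZ_n^\gamma$. We claim that
$$\sum_{n=0}^Nz_n\le CN^{O(\delta)}. \tag{3.2}$$
Take $T=N^{1/\delta}$ and $p=p_*+\delta^2$, and split $z_n$ into three parts.

- By Hölder's inequality, $\mathbb E[Z_n^\gamma;\sigma_T\le n]\le\mathbb P(\sigma_T<\infty)^{\delta/p_*}\le1/N$.
- The event $\{Z_n\le N^{-1/\gamma}\}$ contributes at most $1/N$.
- On the remaining event, $n<\sigma_T$ and $Z_n^\gamma\le N^{(p-\gamma)/\gamma}Z_n^p$. By (3.1), these contributions sum to at most $CN^{(p-\gamma)/\gamma+\delta}$.

This proves (3.2).

For $1\le k\le N$, decompose $Z_N$ according to the last contact $j<k$ and the first contact $n\ge k$. As in [9], the subadditivity of $t\mapsto t^\gamma$ gives, for any $h$,
$$z_N\le\mathbb E[\zeta_0^\gamma]\sum_{0\le j<k\le n\le N}z_j\,K(n-j)^\gamma\,z_{N-n}. \tag{3.3}$$
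Set $\lambda_k:=\mathbb E[\zeta_0^\gamma]\sum_{j<k}z_j\sum_{m\ge k-j}K(m)^\gamma$. If $\lambda_k<1$ for some $k$, then $(z_N)$ is bounded, by (3.3), and so $\mathrm F=0$.

If $p_*>\theta$, there is $s\in(0,1)$ such that, for all small $\delta$, $\sum_{m\ge d}K(m)^\gamma\le Cd^{-s}$. By (3.2),
$$\frac1N\sum_{k=1}^N\lambda_k\le CN^{O(\delta)-s},$$
which tends to zero if $\delta$ is small. So $\lambda_k<1$ for some $k$. By continuity this remains true for some $h>h_c$, a contradiction. We conclude that either $p_*=\theta$ or $p_*>1$.

The mean $\mathbb EZ_n$ equals $u(n)\le1$ at $h_c^a$, and it grows exponentially if $h>h_c^a$. Thus $p_*\ge1$ if and only if $h_c=h_c^a$.

It remains to bound $p_*$ from below when $p_*>1$. Take $T=N^{2/(p_*-1)}$. Hölder's inequality gives $\mathbb E[Z_n;\sigma_T\le n]\le T^{1-p_*}=N^{-2}$. By Hölder's inequality again and (3.1),
$$\sum_{n\le N}u(n)\le1+CN^{1-1/p}\,T^{(p-p_*)/p}.$$
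Using (2.3) and letting $p\searrow p_*$, we get $\min(\alpha,1)\le1-1/p_*$. □

3.2. *Proof of Theorem 2.3.* Here $p_*=\theta$.

*Proof of* (2.11). Fix $p>\theta$ and $k\ge1$, and let $\ell=\ell_k$. Remove $\omega_1,\dots,\omega_\ell$ from the environment: set $\omega'_n=\omega_n$ for $n\le0$ and $\omega_n'=\omega_{n+\ell}$ for $n>0$. Then $\omega'$ has the law of $\omega$ and is independent of $Z_\ell$.

For $\omega'$ on $[-R,R]$, let $H_1$ be the total weight of the configurations that contain $0$, and $H_0$ that of the configurations that avoid $0$. For $\omega$ on $[-R,R+\ell]$, the configurations containing both $0$ and $\ell$ have total weight $Z_\ell H_1$. Those avoiding $[0,\ell]$ are obtained from the ones counted in $H_0$ by lengthening one gap. By (2.2), their total weight is at most $C_KH_0$. Therefore
$$\sum_{i=0}^{\ell}\mathbf P_{-R,R+\ell}(i\in\tau)\ge\frac{Z_\ell H_1}{Z_\ell H_1+C_KH_0}\ge\frac1{1+C_K}\min\Big(1,\ Z_\ell\frac{H_1}{H_0+H_1}\Big).$$
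Take expectations and let $R\to\infty$. We find $(\ell+1)\mathbb E\rho\ge c\,\mathbb P(Z_\ell\ge e^k)\,\mathbb P(\rho\ge e^{-k})$, and so
$$\mathbb P(\rho\ge e^{-k})\le Cke^{pk}\,\mathbb E\rho.$$
Summing over $k$, with $p<q$, gives $\mathbb E\rho^q\le C\,\mathbb E\rho$ for every $q>\theta$.

The opposite bound is obvious for $q\le1$. For $q>1$, pick $q_0\in(\theta,1)$ and write $1=tq_0+(1-t)q$. Then
$$\mathbb E\rho\le(\mathbb E\rho^{q_0})^t(\mathbb E\rho^q)^{1-t}\le C(\mathbb E\rho)^t(\mathbb E\rho^q)^{1-t}.$$
In view of (2.7), this proves (2.11).

*Proof of* (2.12). By convexity, $\partial_h\mathrm F\ge\mathrm F/(h-h_c)$, which gives the lower bound. For the upper bound we show that $\mathrm F$ changes little when $h$ is increased by a small power of $\mathrm F$. Fix a small $\varepsilon>0$ and set $p:=\theta+\varepsilon<1$ and $M:=\lfloor1/\mathrm F\rfloor$. All limits are as $h\searrow h_c$.

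*Step 1: typical bounds.* Let $T_0:=M^{1+\alpha+2\varepsilon}$. The probability that $Z_{a,b}\ge T_0$ for some $0\le a\le b\le3M$ tends to zero. Otherwise, (2.5) and Lemma 2.7(a) would give $\mathrm F\ge c\log M/M$ along a sequence. By (2.14), with probability tending to one,
$$\sum_{0\le a\le b\le3M}Z_{a,b}^p\le M^{1+O(\varepsilon)}. \tag{3.4}$$
We draw two consequences, both using the subadditivity of $t\mapsto t^p$.

First, $\max_{a\le2M}\zeta_a\le M^\varepsilon$ with probability tending to one, and $1/p\le1+\alpha$. Hence there is $T=M^{1+\alpha+O(\varepsilon)}$ such that
$$\mathbb P(S([1,2M])\le T)\to1. \tag{3.5}$$

Second, let $B_a:=\sum_{n=1}^{2M}Z_{a,a+n}$. On the event (3.4), $\sum_{a=0}^{M-1}B_a^p\le M^{1+O(\varepsilon)}$. So at most $M^{1-\varepsilon}$ of these $M$ variables exceed a suitable $y=M^{O(\varepsilon)}$. Since they all have the same law,
$$\mathbb P(B_0\le y)\to1. \tag{3.6}$$

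*Step 2: from a global restriction to a local one.* We claim that
$$\chi:=\sum_{n=1}^M\mathbb E\big[Z_n^p\,;\,S([1,n])\le T\big]\le M^{O(\varepsilon)}. \tag{3.7}$$
Fix $0\le a<b\le2M$, and set $I_-=[1,a]$, $J=(a,b]$ and $I_+=(b,2M]$. Define
$$B_-:=\sum_{\emptyset\ne A\subset I_-}w(A)K(a+1-\max A),\qquad B_+:=\sum_{\emptyset\ne A\subset I_+}K(\min A-b)\,w(A).$$
Each of these is stochastically dominated by $B_0$. Using (2.2) for the gap that crosses from one interval to the next, we have
$$S(I_-\cup J)\le S(I_-)+(1+C_KB_-)S(J),$$
$$S([1,2M])\le S(I_+)+(1+C_KB_+)S(I_-\cup J).$$

The event $\{S(I_\pm)\le T,\ B_\pm\le y\}$ is independent of the environment in $J$. By (3.5) and (3.6), it eventually has probability at least $1/2$, uniformly in $a$ and $b$. On this event, $S(J)\le T$ implies $S([1,2M])\le T_1:=3(1+C_Ky)^2T$. Hence, by (2.5) and (2.14),
$$\frac M2\chi\le\frac12\sum_{0\le a<b\le2M}\mathbb E\big[Z_{a,b}^p;S((a,b])\le T\big]\le\mathbb E\Big[\sum_{0\le a<b\le 2M}Z_{a,b}^p\,;\,S([1,2M])\le T_1\Big]\le C(\log M)^2T_1^p.$$
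Since $T_1^p=M^{1+O(\varepsilon)}$, (3.7) follows.

*Step 3: raising $h$.* By (3.7), we can choose $\eta=M^{-O(\varepsilon)}\le1$ with $(e^\eta-1)^p\chi\le1/2$. Let $S'$ denote $S([1,M])$ computed at $h+\eta$. At each interior point of a set, write $e^\eta=1+(e^\eta-1)$ and expand the product. This gives
$$S'\le e^{2\eta}\sum_{k\ge0}(e^\eta-1)^{(k-1)_+}\sum_{1\le i_0<\dots<i_k\le M}\zeta_{i_0}\prod_{j=1}^kZ_{i_{j-1},i_j},$$
where the weights on the right are computed at $h$.

On $G:=\{S([1,M])\le T\}$ we have $S((i_{j-1},i_j])\le T$ for each $j$. These conditions concern disjoint intervals. Subadditivity and independence therefore give
$$\mathbb E[(S')^p;G]\le CM\sum_{k\ge0}(e^\eta-1)^{p(k-1)_+}\chi^k\le CM(1+2\chi).$$
Together with (3.5), this shows that $\mathbb P(S'\le M^{3/\theta})\to1$. By Lemma 2.7(b), $\mathrm F(\beta,h+\eta)\le C\log M/M$. By convexity,
$$\partial_h\mathrm F(\beta,h)\le\mathrm F(\beta,h+\eta)/\eta\le M^{-1+O(\varepsilon)}.$$
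As $\varepsilon$ is arbitrary, (2.12) is proved. □

3.3. *The upper bound.* Under the assumptions of Theorem 2.2, we show that in both limits
$$\mathbb E\rho^{p_*}\le\xi^{-\kappa p_*+o(1)}. \tag{3.8}$$

*Case* (R), *limit* (L1). For $q>\theta$, Theorem 2.3 gives $\mathbb E\rho^\theta\le(\mathbb E\rho^q)^{\theta/q}=\xi^{-\theta/q+o(1)}$. Let $q\searrow\theta$.

*Case* (R), *limit* (L2). Take $\gamma=\theta-\delta$ and average (3.3) over $k\in[1,N]$. By (3.2),
$$z_N\le\frac CN\max_{d\le N}\big(dK(d)^\gamma\big)\Big(\sum_{j\le N}z_j\Big)^2\le CN^{-1+O(\delta)}.$$
By (2.5), $\rho\le Z_{-N,0}Z_{0,N}/(K(2N)\zeta_N)$, and $Z_{0,N}/\zeta_N$ is independent of $\zeta_N$. So
$$\mathbb E\rho^\theta\le\mathbb E\rho^\gamma\le Cz_N^2K(2N)^{-\gamma}\le CN^{-1+O(\delta)}.$$

*Case* (I). Set $\Delta:=h-h_c$, so that $\mathbb E\zeta_0=e^\Delta$. Let $\varepsilon>0$ be small. We first check that
$$\xi\le\Delta^{-1/\alpha+o(1)}\qquad\text{in the limit (L1).} \tag{3.9}$$
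Let $n=\lceil\Delta^{-1/(\alpha-2\varepsilon)}\rceil$. We have $\mathbf P(\tau_m>n)\le m\mathbf E[\tau_1\wedge n]/n$. So the trajectories with fewer than $n^{\alpha-\varepsilon}$ contacts in $[1,n]$ contribute $o(1)$ to $\mathbb EW_n$ at $h_c$.

By Proposition 2.10 and the Paley–Zygmund inequality, $\mathbb P(W_n\ge1/2)\ge c$ at $h_c$. Hence, at $h$, we have $W_n\ge\frac14\exp(n^\varepsilon)$ with probability at least $c/2$. Since $W_n\le(n+1)\max_{a\le n}Z_a$, Lemma 2.7(a) gives $\mathrm F\ge1/n$ for large $n$. This proves (3.9).

Next, define
$$U_+(n):=\sum_{0\le j<n}Z_{0,j},\qquad U_-(n):=\sum_{-n<i\le0}\widehat Z_{i,0}/\zeta_0.$$
The subsets of $(-n,n)$ that contain $0$ have total weight $U_-(n)\zeta_0U_+(n)$. The three factors are independent, and $U_-(n)$ has the law of $U_+(n)$. Fix $q\in(1,p_*)$, and let a superscript $c$ denote evaluation at $h_c$. By (2.15) and Proposition 2.10,
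$$\|U_+^c(n)\|_q\le C/\overline K(n). \tag{3.10}$$

For a large integer $d$, put $m=\lceil d^{\alpha+\varepsilon}\rceil$ and $D=\lceil d^{1+2\varepsilon}\rceil$. We claim that
$$\|\mathbf P_{-R,R}(0\in\tau)\|_q\le d^{\alpha-1+O(\varepsilon)}\qquad\text{if }\Delta\le1/m\text{ and }R\ge2D. \tag{3.11}$$
Granting this, take $d=\lfloor\Delta^{-1/(\alpha+2\varepsilon)}\rfloor$ in (L1) and use (3.9), or take $d=\lfloor N^{1-3\varepsilon}\rfloor$ in (L2). We get $\mathbb E\rho^{p_*}\le\mathbb E\rho^q\le\xi^{-(1-\alpha)q+o(1)}$, and (3.8) follows as $q\nearrow p_*$.

To prove (3.11), we first discard some paths. When $0\in\tau$, let $0=t_0<t_1<\cdots$ be the nonnegative contacts. Let $\mathcal E_+$ be the event that $0\in\tau$ and that, for some $k\le m$, the first $k$ gaps are shorter than $d$ and either $k=m$ or $t_k\ge D$. For the smallest such $k$, we have $t_k<2D$.

Given that $0$ and $n$ are contacts, the part of $\tau$ between them has law $\mathbf P_{0,n}$. Bound its normalization $Z_n$ below by $K(n)\zeta_n$, average over $\omega$, and sum over $n=t_k$. This gives
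$$\mathbb E\,\mathbf P_{-R,R}(\mathcal E_+)\le CD^{2+\alpha}e^{\Delta m}\Big[(1-\overline K(d))^m+\mathbf P\Big(\sum_{i=1}^m(\tau_i-\tau_{i-1})\wedge d\ge D\Big)\Big].$$
Here $m\overline K(d)=d^{\varepsilon+o(1)}$. By the exponential Markov inequality, the last probability is at most
$$\exp\big(-D/d+2m\,\mathbf E[\tau_1\wedge d]/d\big)=\exp\big(-d^{2\varepsilon}+d^{\varepsilon+o(1)}\big).$$
So $\mathbb E\,\mathbf P_{-R,R}(\mathcal E_+)$ decays faster than any power of $d$. The same holds for the mirror event $\mathcal E_-$.

Suppose that $0\in\tau$ and that neither $\mathcal E_+$ nor $\mathcal E_-$ occurs. Then $\tau$ contains a set $A\subset(-D,D)$ of fewer than $2m$ consecutive contacts, with $0\in A$, that is flanked by gaps of length at least $d$. Call $a\le-d$ and $b\ge d$ the contacts just before and just after $A$.

We compare with the configurations in which $A$ is replaced by an arbitrary nonempty $A'\subset(-d,d)$. Such a configuration determines $a$ and $b$. By (2.2), the weight of each flanking gap before the replacement is at most $C(D/d)^{2+\alpha}$ times its weight afterwards. Moreover, $w(A)\le e^2w^c(A)$ and $w(A')\ge w^c(A')$. Hence
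$$\mathbf P_{-R,R}(0\in\tau)\le\mathbf P_{-R,R}(\mathcal E_+\cup\mathcal E_-)+C\Big(\frac Dd\Big)^{4+2\alpha}\frac{U^c_-(D)\,\zeta_0^c\,U^c_+(D)}{S^c((-d,d))}. \tag{3.12}$$

It remains to bound the denominator. For an interval $I$ of length $n$, (2.3) gives $\mathbb ES^c(I)\ge cn/\overline K(n)$, and (3.10) gives $\|S^c(I)\|_q\le Cn/\overline K(n)$. By the Paley–Zygmund inequality, $S^c(I)\ge cn/\overline K(n)$ with probability at least $c$.

The interval $(-d,d)$ contains at least $d^\varepsilon$ disjoint intervals of length $\lfloor d^{1-\varepsilon}\rfloor$. So $S^c((-d,d))\ge d^{1+\alpha-O(\varepsilon)}$, except with probability $e^{-cd^\varepsilon}$. By (3.10), the numerator in (3.12) has $L^q$ norm at most $d^{2\alpha+O(\varepsilon)}$. Since the left-hand side of (3.12) is at most one, (3.11) follows. □

3.4. *The lower bound and the proof of Theorem 2.2.* Fix a small $\varepsilon>0$ and an integer $0\le k\le\kappa\log\xi$. Take $\ell=\ell_k$ from Lemma 2.8(a), for some $p>p_*$, with the convention $\ell_0=0$. We show that in both limits, uniformly in $k$,
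$$\mathbb P\big(\rho\ge e^k\xi^{-\kappa-O(\varepsilon)}\big)\ge(1-o(1))\,\mathbb P(Z_\ell\ge e^k). \tag{3.13}$$
We work with $\mathbf P_{-R,R}$, where $R=N$ in (L2) and $R\to\infty$ in (L1).

For $n\le R$ a power of two, let $\mathcal D_n:=\{n\le\operatorname{dist}(0,\tau)<2n\}$. These events partition $\{0\notin\tau\}$. Take a configuration in $\mathcal D_n$, with consecutive contacts $a<0<b$, and add to it a nonempty set $A\subset(-n,n)$. This operation is injective. It multiplies the weight by
$$\frac{K(\min A-a)\,w(A)\,K(b-\max A)}{K(b-a)}\ge cK(n)\,w(A).$$
The inequality follows from (2.2), because one of the new gaps is shorter than $3n$ and the other is shorter than $b-a$. Summing over $A\ni0$, or over $A\subset(-n,0]$, we get
$$\mathbf P_{-R,R}(\mathcal D_n)\le\frac C{K(n)}\min\Big(\frac{\mathbf P_{-R,R}(0\in\tau)}{U_-(n)\zeta_0U_+(n)},\ \frac1{S((-n,0])}\Big). \tag{3.14}$$

Let $n_0:=\xi^{1+\varepsilon}$. In (L2) there is no $n>n_0$ to consider. In (L1), Lemma 2.7(b) shows that, with probability tending to one, $S((-n,0])\ge n^{3+\alpha}$ for all dyadic $n>n_0$. By (3.14), the corresponding events $\mathcal D_n$ then have total probability at most $1/2$. In both limits we obtain
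$$\frac12\le\rho\,\Big[1+\sum_{n\le n_0\text{ dyadic}}\frac C{K(n)U_-(n)\zeta_0U_+(n)}\Big]. \tag{3.15}$$

Set $s:=0$ in case (R) and $s:=\alpha$ in case (I), so that $\kappa=1+\alpha-2s$. There is an almost surely positive random variable $\Theta$, not depending on $h$, such that
$$U_+(n)\ge\Theta\,n^{s-\varepsilon}\qquad\text{for all }n\ge1.$$
In case (R) this is clear, since $U_+\ge1$. In case (I) it follows from Proposition 2.10, (2.3) and
$$n\inf_jW^c_j\le\sum_{j<n}W^c_j\le U_+(n)\,\mathbf E[\tau_1\wedge n].$$
The same bound holds for $U_-(n)$, with a copy $\Theta_-$ of $\Theta$. It also holds for $U'_+(n):=\sum_{0\le j<n}Z_{\ell,\ell+j}$, with another copy $\Theta'$.

Consider the event on which $\zeta_0,\Theta_-,\Theta'\ge\xi^{-\varepsilon}$ and, in (L1), the above bounds on $S((-n,0])$ hold. Its probability tends to one, and it is independent of $\omega_1,\dots,\omega_\ell$. Suppose that it occurs and that $Z_\ell\ge e^k$.

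For $2\ell<n\le n_0$, we use $U_+(n)\ge Z_\ell U_+'(n-\ell)$ to find
$$K(n)U_-(n)\zeta_0U_+(n)\ge ce^k\xi^{-3\varepsilon}n^{-\kappa-3\varepsilon}\ge e^k\xi^{-\kappa-O(\varepsilon)}.$$
For $n\le2\ell\le C\log\xi$, the left-hand side is at least $\xi^{-2\varepsilon}$, because $U_\pm\ge1$. Since $e^k\le\xi^\kappa$, the same final bound holds. The sum in (3.15) has at most $C\log\xi$ terms, and (3.13) follows.

We can now conclude. By (3.8) and Markov's inequality, $\mathbb P(\rho\ge\xi^{-x})\le\xi^{-p_*(\kappa-x)+o(1)}$ for $x<\kappa$. Together with (3.13) for $k=0$, this gives the convergence in probability.

For $x\in(0,\kappa)$, apply (3.13) with $k=\lceil(\kappa-x+C'\varepsilon)\log\xi\rceil$, where $C'$ is large enough to absorb the term $O(\varepsilon)$. Use Lemma 2.8(a), and let $\varepsilon\searrow0$ and $p\searrow p_*$. This completes the proof of (2.9).

The upper bound in (2.10) follows from (3.8), by Jensen's inequality if $q\le p_*$ and from $\rho\le1$ if $q\ge p_*$. For the lower bound, write $\mathbb E\rho^q\ge\xi^{-qx}\mathbb P(\rho\ge\xi^{-x})$. Then let $x\nearrow\kappa$ if $q\le p_*$, and $x\searrow0$ otherwise. □

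## 4. Proof of the corollary to the main results.

Part (a) is (2.10) for $q=1$ and $q=2$, together with the fact that, in case (I), $p_*<2$ when $\beta>\beta_2$.

For (b), the function $N^{-1}\mathbb E\log Z_N$ is convex in $(\beta,h)$. By Gaussian integration by parts and the convergence recalled in Section 2.2, its gradient converges to $(\beta\,\mathbb E[\rho-\rho^2],\,\mathbb E\rho)$ when $h>h_c$. So, for every $\beta'>0$,
$$0=\mathrm F(\beta',h_c(\beta'))\ge\beta\,\mathbb E[\rho-\rho^2]\,(\beta'-\beta)+\mathbb E[\rho]\,(h_c(\beta')-h).$$
Divide by $\mathbb E\rho$ and let $h\searrow h_c(\beta)$. Any limit point $r$ of $\mathbb E\rho^2/\mathbb E\rho$ satisfies
$$h_c(\beta')\le h_c(\beta)-\beta(1-r)(\beta'-\beta)\qquad\text{for all }\beta'>0.$$
This forces $h_c'(\beta)=-\beta(1-r)$. Finally, $r>0$ by (2.11). □

## 5. On large values of partition functions.

5.1. *Proof of Lemma 2.7.* (a) This is the rare stretch argument of [6, 13]. Cut $\mathbb N$ into blocks of length $n$. Call a block good if it contains $a\le b$ with $\widehat Z_{a,b}\ge T$. Let $[a_j,b_j]$ be such an interval in the $j$th good block, and set $b_0=0$. Then
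$$Z_{b_J}\ge T^J\prod_{j\le J}K(a_j-b_{j-1}).$$
We have $a_j-b_{j-1}\le2ng_j$, where the $g_j$ are independent geometric variables of mean $1/r$. Also $b_J/J\to n/r$. The claim follows from the bound $\log K(m)\ge-(1+\alpha+\varepsilon)\log m-C$, the law of large numbers and $\mathbb E\log g_1\le\log(1/r)$.

(b) Let $s_0=0$, and let $s_{j+1}$ be the first $s>s_j$ such that $S((s_j,s])>T$ or $s=s_j+n$. The pairs $(s_j-s_{j-1},\zeta_{s_j})$ are i.i.d., and $\mathbb Es_1\ge n\,\mathbb P(S([1,n])\le T)$. By (2.5) and (2.6),
$$\log Z_{s_J}\le\sum_{j\le J}\big[\log(1+T)+\log(1+\zeta_{s_j})\big].$$
Since $\mathbb E\log(1+\zeta_{s_1})\le\log(1+n\mathbb E\zeta_0)$, the law of large numbers gives the result. □

5.2. *Proof of Lemma 2.8.* By monotonicity in $h$, we may take $h=h_c$.

(a) Choose $p'\in(p_*,p)$ and $n_1$ with $\mathbb EZ_{n_1}^{p'}>1$. Let $\psi(t):=\log\mathbb EZ_{n_1}^t$. By convexity, $v:=\psi'(p')\ge\psi(p')/p'>0$. By (2.5), $\log Z_{mn_1}$ is at least a sum $X$ of $m$ independent copies of $\log Z_{n_1}$.

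Choose $\delta\in(0,v)$ with $p'(v+\delta)\le p(v-\delta)$, and take $m=\lceil k/(v-\delta)\rceil$. Under the law tilted by $e^{p'X}$, we have $|X-mv|\le m\delta$ with probability at least $1/2$, if $k$ is large. Therefore
$$\mathbb P(X\ge k)\ge\tfrac12e^{m\psi(p')-p'm(v+\delta)}\ge ce^{-pk}.$$
We set $\ell_k=mn_1$. The finitely many remaining values of $k$ are covered by decreasing $c$.

(b) Restarting at successive passage times and using (2.5), we get
$$\mathbb P(\sigma_T\le m)^k\le\mathbb P\Big(\max_{1\le n\le km}Z_n\ge T^k\Big)\le km\,T^{-kp_*}.$$
Take $k$th roots, and let $k\to\infty$ and then $m\to\infty$. □

5.3. *Proof of Proposition 2.9.* Let $(X_n)_{n\ge0}$ be a positive process adapted to a filtration $(\mathcal G_n)$. Assume that $X_{n+m}\ge X_nV_{n,m}$, where $V_{n,m}$ is independent of $\mathcal G_n$ and has the law of $Z_m$. Let $\sigma:=\inf\{n:X_n\ge T\}$. We claim that, for every stopping time $\eta$,
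$$\mathbb E\Big[\sum_{\eta\le n<\sigma}X_n^p\,\Big|\,\mathcal G_\eta\Big]\le C_1T^p\,\mathbb P(\sigma<\infty\mid\mathcal G_\eta). \tag{5.1}$$
The case $X_n=Z_n$, $\eta=0$ is (2.13).

Take $\ell_k$ from Lemma 2.8(a), with an exponent $p'\in(p_*,p)$. For $k\ge1$, call $n$ a $k$-time if $\eta\le n<\sigma$ and $Te^{-k}\le X_n<Te^{1-k}$. Let $n_1$ be the first $k$-time, and let $n_{j+1}$ be the first $k$-time that is at least $n_j+\ell_k$.

On the event $\{n_j<\infty,\ V_{n_j,\ell_k}\ge e^k\}$ we have $\sigma\le n_j+\ell_k$, and hence $n_{j+1}=\infty$. As $j$ varies, these events are thus disjoint and contained in $\{\sigma<\infty\}$. It follows that
$$ce^{-p'k}\sum_j\mathbb P(n_j<\infty\mid\mathcal G_\eta)\le\mathbb P(\sigma<\infty\mid\mathcal G_\eta).$$
The number of $k$-times is at most $\ell_k\,\#\{j:n_j<\infty\}$. Each of them contributes at most $T^pe^{p(1-k)}$ to the sum in (5.1). Since $\sum_kke^{-(p-p')k}<\infty$, (5.1) is proved.

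We now iterate, as in Khas'minskii's lemma. Cut the sum $\sum_{n<\sigma}X_n^p$ each time the current piece reaches $2C_1T^p$. Each piece is at most $(2C_1+1)T^p$. By (5.1), each new cut occurs with conditional probability at most $1/2$. Hence, for every integer $j\ge1$,
$$\mathbb P\Big(\sum_{n<\sigma}X_n^p\ge v_jT^p\Big)\le2^{-j},\qquad v_j:=j(2C_1+1). \tag{5.2}$$

To prove (2.14), take $j=\lceil4\log_2n\rceil$, and suppose that $Z_{a,b}<T$ for all $0\le a\le b\le n$.

For each $b\le n$, apply (5.2) to the backward process $X_i=Z_{b-i,b}$, with $\mathcal G_i$ generated by the environment in $(b-i,b]$. Outside an event of probability at most $(n+1)2^{-j}$, we obtain
$$\widetilde X_b:=\Big(\sum_{a=0}^bZ_{a,b}^p\Big)^{1/p}<v_j^{1/p}\,T\qquad\text{for all }b\le n.$$
The forward process $\widetilde X$ satisfies $\widetilde X_{b+m}\ge\widetilde X_bZ_{b,b+m}$. So (5.2) applies to it, with threshold $v_j^{1/p}T$. Outside one more event of probability at most $2^{-j}$, this gives $\sum_{b\le n}\widetilde X_b^p\le v_j^2T^p$.

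The exceptional events have total probability at most $(n+2)n^{-4}$, and on them the sum is at most $(n+1)^2T^p$. This proves (2.14). □

5.4. *Proof of Proposition 2.10.* Here $\mathbb E\zeta_0=1$. Let $v:=\operatorname{Var}\zeta_0=e^{\beta^2}-1$, let $\mathcal F_n$ be generated by $\omega_1,\dots,\omega_n$, and set $W_n^*:=\max_{k\le n}W_k$. From (2.15),
$$W_n-W_{n-1}=(\zeta_n-1)Y_n,\qquad Y_n:=Z_n/\zeta_n=\sum_{a=0}^{n-1}Z_aK(n-a),$$
and $Y_n$ is $\mathcal F_{n-1}$-measurable.

*The case $\beta>\beta_2$.* Then $p_*<2$. By Jensen's inequality, $Y_n^2\le\sum_{a<n}Z_a^2K(n-a)$. Hence $\sum_{n\le\sigma_T}Y_n^2\le\sum_{a<\sigma_T}Z_a^2$, and (3.1) gives $\mathbb EW_{n\wedge\sigma_T}^2\le1+CT^{2-p_*}$. By Doob's inequality and Lemma 2.8(b),
$$\mathbb P\Big(\sup_nW_n\ge T\Big)\le\mathbb P(\sigma_T<\infty)+CT^{-2}(1+T^{2-p_*})\le CT^{-p_*}.$$
So $W$ is bounded in $L^p$ for $p<p_*$.

*The case $\beta<\beta_2$.* Then $v\sum_{n\ge1}u(n)^2<1$. For $m>k$, let $y_m:=\mathbb E[Y_m\mid\mathcal F_k]$. The martingale decomposition of $Y_m$ reads
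$$Y_m=y_m+\sum_{k<j<m}(\zeta_j-1)Y_j\,u(m-j).$$
Taking conditional second moments and summing over $m$, we find
$$\sum_{m>k}\mathbb E[Y_m^2\mid\mathcal F_k]\le C\sum_{m>k}y_m^2.$$

Let $\nu_d(j):=K(d+j)/\overline K(d)$ for $j\ge1$. Decomposing over the gap that straddles $k$ gives
$$y_m=\sum_{a\le k}Z_a\overline K(k-a)\,(\nu_{k-a}*u)(m-k).$$
By Minkowski's inequality,
$$\sum_{m>k}\mathbb E[Y_m^2\mid\mathcal F_k]\le C\Gamma_k^2,\qquad\Gamma_k:=\sum_{a=0}^kZ_a\overline K(k-a)\,\|\nu_{k-a}*u\|_{\ell^2}. \tag{5.3}$$
For $k=0$, this shows that $W$ is bounded in $L^2$.

Now let $2<p<p_*$. By Lemma 2.8(b), $Z^*:=\sup_nZ_n$ is in $L^p$. We have $u\in\ell^2$ and $\sup_j\nu_d(j)\to0$ as $d\to\infty$. Approximating $u$ by finitely supported sequences, we see that $\|\nu_d*u\|_{\ell^2}\to0$. Split the sum in (5.3) according to whether $k-a$ is large. For every $\varepsilon>0$, we obtain
$$\Gamma_k\le C_\varepsilon Z^*+\varepsilon W_k. \tag{5.4}$$

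Let $Q_k:=\sum_{m\le k}Y_m^2$, which is $\mathcal F_{k-1}$-measurable, and let $r=p/2$. Following Garsia's classical argument, summation by parts gives
$$Q_n^r\le r\sum_{k=1}^n(Q_k^{r-1}-Q_{k-1}^{r-1})(Q_n-Q_{k-1}).$$
Conditioning the $k$th term on $\mathcal F_{k-1}$ and using (5.3), we get $\mathbb EQ_n^r\le C\,\mathbb E[Q_n^{r-1}\max_{k<n}\Gamma_k^2]$. By Hölder's inequality, $\|Q_n^{1/2}\|_p\le C\|\max_{k<n}\Gamma_k\|_p$.

Burkholder's inequality [7, Theorem 21.1] bounds $\|W_n^*\|_p$ by a constant times
$$1+\|(vQ_n)^{1/2}\|_p+\Big\|\max_{k\le n}|W_k-W_{k-1}|\Big\|_p.$$
Since $|W_k-W_{k-1}|=|Z_k-Y_k|\le Z^*$, (5.4) yields
$$\|W_n^*\|_p\le C\big(1+(C_\varepsilon+1)\|Z^*\|_p+\varepsilon\|W_n^*\|_p\big),$$
where $C$ depends neither on $n$ nor on $\varepsilon$. The left-hand side is finite, so taking $\varepsilon$ small gives a bound uniform in $n$.

In both cases $W$ is uniformly integrable, so its limit is positive with positive probability. Positivity of the limit is unaffected by changing finitely many $\omega_n$. By the zero-one law it holds almost surely, and so $\inf_nW_n>0$. □
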